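\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}
\usepackage[matrix,arrow,curve]{xy}
\usepackage[margin=2cm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}

\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\kbar}{\overline{\Bbbk}}

\title[Del Pezzo surfaces of degree one and $2$-extensions]{Del Pezzo surfaces of degree one,\\ $2$-extensions and unirationality}
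\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that a del Pezzo surface of degree $1$ over a number field is unirational if it is split by a quadratic extension. Over a local field of characteristic zero, we prove unirationality whenever the degree of the splitting field is a power of $2$. In particular, every geometrically rational surface with a point over such a field becomes unirational over an extension of odd degree.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\Bbbk$ be a field of characteristic zero, and let $S$ be a smooth del Pezzo surface over $\Bbbk$ of degree $d=K_S^2$. For $d\ge 3$, a single $\Bbbk$-point makes $S$ unirational \cite{Manin,KollarCubic}. For $d=2$, the same holds if the point is off the ramification curve of the anticanonical double cover \cite{STVA,Gao}, and most points on this curve also suffice \cite{Shramov}.

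From now on, let $d=1$. Such a surface always has a $\Bbbk$-point, and it is unirational if its Picard rank $\rho(S)$ is at least $2$, by a theorem of Koll\'ar and Mella \cite[Corollary~8]{KollarMella}. The first unirational examples with $\rho(S)=1$ are due to Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP}. They are Jacobians of anticanonical pencils on unirational del Pezzo surfaces of higher degree. The same paper shows that $S$ is always unirational when $\Bbbk=\R$. For $\Bbbk=\mathbb C(t)$, Massarenti \cite{Massarenti} deduced that $S$ is unirational if the Galois group preserves a pair of opposite roots in $\Pic(S_{\kbar})$.

\begin{remark}
Suppose that $\Bbbk$ is a number field and $\rho(S)=1$. Then even the Zariski density of $S(\Bbbk)$ is an open problem. It is known for the examples in \cite{CLOP}, and for surfaces with a suitable rational point, a nodal anticanonical curve over $\Bbbk$, or a special equation; see \cite{SalgadoVanLuijk,DesjardinsWinter,DSW} and the references there.
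\end{remark}

The \emph{splitting field} of $S$ is the smallest Galois extension of $\Bbbk$ over which all $240$ lines of $S_{\kbar}$ are defined. Every real surface is split by a quadratic extension. Our goal is to show that this property alone forces unirationality over number fields, and that a much weaker one does so over $p$-adic fields.

\begin{theorem}
\label{thm:global}
Let $\Bbbk$ be a number field. Then every del Pezzo surface of degree $1$ over $\Bbbk$ that is split by a quadratic extension is unirational over $\Bbbk$.
\end{theorem}

No generality assumption is made, and no rational point other than the anticanonical base point is assumed. Theorem~\ref{thm:diagonal} below also covers many multiquadratic splitting fields. In terms of elliptic curves, we get

\begin{corollary}
\label{cor:twists}
Let $\Bbbk$ be a number field, and let
$$
\big\{y^2=x^3+a_4(u,v)x+a_6(u,v)\big\}\subset\Pp_{\Bbbk}(1_u,1_v,2_x,3_y)
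$$
be the blow up of $\Pp^2_{\Bbbk}$ at eight $\Bbbk$-points in general position. Then, for every $c\in\Bbbk^*$, the twisted surface $cy^2=x^3+a_4(u,v)x+a_6(u,v)$ is unirational over $\Bbbk$, and the elliptic curve $cy^2=x^3+a_4(t,1)x+a_6(t,1)$ has positive rank for infinitely many $t\in\Bbbk$.
\end{corollary}

By a \emph{local field} we mean $\R$, $\mathbb C$ or a finite extension of $\Q_p$. We prove

\begin{theorem}
\label{thm:local}
Let $S$ be a del Pezzo surface of degree $1$ over a local field $\Bbbk$.
\begin{enumerate}[label=\rm(\roman*)]
\item If the degree of the splitting field of $S$ is a power of $2$, then $S$ is unirational over $\Bbbk$.
\item In all cases, $S$ is unirational over an extension of $\Bbbk$ of odd degree at most $135$.
\end{enumerate}
\end{theorem}

There is no restriction on $p$ or on the reduction of $S$. For $\Bbbk=\R$, either assertion recovers the unirationality statement of \cite[Theorem~1.7]{CLOP}. Combining Theorem~\ref{thm:local} with known results, we obtain

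\begin{corollary}
\label{cor:all-surfaces}
Let $X$ be a smooth projective geometrically rational surface over a local field $\Bbbk$ such that $X(\Bbbk)\ne\varnothing$. If $\Gal(\kbar/\Bbbk)$ acts on $\Pic(X_{\kbar})$ through a $2$-group, then $X$ is unirational over $\Bbbk$. In all cases, $X$ is unirational over an extension of $\Bbbk$ of odd degree.
\end{corollary}

These results do not settle the unirationality problem in degree $1$, over number fields or over $\Q_p$. Our method needs the Galois group to preserve a root subsystem $\mathrm D_8\subset\mathrm E_8$.

Let us outline the construction. The proof of \cite[Lemma~5.3]{CLOP} twists the anticanonical elliptic fibration by a root of its Mordell--Weil lattice. We twist it using a vector of square $4$ instead, which gives a genus-one fibration $\theta\colon Y\to\Pp^1$ that also has a conic bundle structure $f\colon Y\to B$ with eight singular fibers. The surface $Y$ dominates $S$, but it may have no $\Bbbk$-points. So we pass to a threefold, which fits into the following commutative diagram:
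$$
\xymatrix{
&T\ar@{->}[dl]_{s}\ar@{->}[dr]^{g}\ar@{-->}[rr]^{\psi} && T\ar@{->}[dl]_{g}\ar@{->}[dr]^{s}&\\
J&&\Sym^2(B)&& J}
$$
where
\begin{itemize}
\item $J$ is the blow up of $S$ at the base point of $|-K_S|$,
\item $T$ is the relative symmetric square of $\theta$,
\item $s$ is the Abel--Jacobi map, whose fibers are conics,
\item $g$ is induced by $f$, and its general fibers are curves of genus $1$,
\item $\psi$ is multiplication by $-3$ along the fibers of $g$.
\end{itemize}
We show that $\psi$ mixes the conics well enough for $S$ to be unirational as soon as $T(\Bbbk)$ is Zariski dense. Over number fields, density comes from prime values of linear forms \cite{GreenTao,GTZ,Kai}. Over local fields, it comes from Lichtenbaum's theorem on period and index \cite{Lichtenbaum}.

Several ingredients have a history. Moving rational multisections by fiberwise multiplication is a standard device; see, for example, \cite{BogomolovTschinkel}. Symmetric powers of conic bundles are used in \cite{KollarMella}, and two-dimensional families of genus-one curves on special del Pezzo surfaces of degree $1$ are used in \cite{DesjardinsWinter,DSW}. Rational multisections of conic bundles with eight singular fibers that are split by one quadratic extension were studied by Mestre \cite{Mestre}, whose construction we do not need.

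\subsection*{Structure of the paper}
Section~\ref{sec:fibrations} introduces the surface $Y$ and its conic bundle. Section~\ref{sec:construction} contains the unirationality construction. Theorem~\ref{thm:global} and Corollary~\ref{cor:twists} are proved in Section~\ref{sec:global}, while Theorem~\ref{thm:local} and Corollary~\ref{cor:all-surfaces} are proved in Section~\ref{sec:local}.

\section{Genus-one fibrations and conic bundles}
\label{sec:fibrations}

Let $S$ be a del Pezzo surface of degree $1$ over a field $\Bbbk$ of characteristic zero. Let $J\to S$ be the blow up of the base point of $|-K_S|$, and let $\vartheta\colon J\to\Pp^1$ be the resulting elliptic fibration, whose zero section is the exceptional curve. All geometric fibers of $\vartheta$ are integral, and $-K_J$ is the class $F$ of a fiber.

Let $\Lambda$ be the group of sections of $\vartheta_{\kbar}$. For $a\in\Lambda$, we write $C_a\subset J_{\kbar}$ for the corresponding $(-1)$-curve. By \cite{Shioda}, the height pairing makes $\Lambda$ a positive definite lattice of type $\mathrm E_8$, one has
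\begin{equation}
\label{eq:height}
C_a\cdot C_b=\tfrac12(a-b)^2-1,
\end{equation}
and $\Lambda$ is isomorphic to $K_S^\perp\subset\Pic(S_{\kbar})$ as a $\Gal(\kbar/\Bbbk)$-module; see also \cite[Lemma~2.3]{CLOP}. Translation by $a\in\Lambda$ extends to an automorphism $t_a$ of $J_{\kbar}$, since $\vartheta$ is relatively minimal.

The lattice $\Lambda$ has $240$ vectors of square $2$ and $2160$ vectors of square $4$. We recall a classical fact.

\begin{lemma}
\label{lemma:frames}
The vectors of square $4$ fall into $135$ classes modulo $2\Lambda$. Those in one class have the form $\pm e_1,\ldots,\pm e_8$, where $e_1,\ldots,e_8$ are pairwise orthogonal.
\end{lemma}

\begin{proof}
Let $v$ and $w$ be congruent modulo $2\Lambda$, with $v^2\le 4$, $w^2\le 4$ and $v\ne\pm w$. Then
$$
16\le (v+w)^2+(v-w)^2=2v^2+2w^2\le 16,
$$
so $v^2=w^2=4$ and $v\cdot w=0$. Hence, the vectors of square at most $2$ occupy $121$ of the $256$ classes, these classes have no vectors of square $4$, and each of the other $135$ classes has at most $16$ of them. It remains to note that $2160=135\cdot 16$.
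\end{proof}

\begin{definition}
A set $\{\pm e_1,\ldots,\pm e_8\}$ as in Lemma~\ref{lemma:frames} is a \emph{frame}. It is \emph{invariant} if it is preserved by $\Gal(\kbar/\Bbbk)$. It is \emph{diagonal} if $\sigma(e_i)=\pm e_i$ for every $i$ and every $\sigma\in\Gal(\kbar/\Bbbk)$.
\end{definition}

The root subsystem $\mathrm D_8$ mentioned in Section~\ref{sec:intro} consists of the vectors $\frac12(\pm e_i\pm e_j)$ with $i\ne j$.

\begin{lemma}
\label{lemma:existence}
The following assertions hold:
\begin{enumerate}[label=\rm(\roman*)]
\item $S$ has an invariant frame over an extension of $\Bbbk$ of odd degree at most $135$,
\item if the degree of the splitting field is a power of $2$, then $S$ has an invariant frame over $\Bbbk$,
\item if $\rho(S)=1$ and $S$ is split by a quadratic extension, then every frame is diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $135$ is odd, some Galois orbit of frames has odd length. This gives (i) and (ii). In (iii), the Galois group acts on $\Lambda$ through an involution that fixes no nonzero vector, so this involution is $-\mathrm{id}$.
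\end{proof}

Suppose that $\{\pm e_1,\ldots,\pm e_8\}$ is an invariant frame, and put $e=e_1$. For $\sigma\in\Gal(\kbar/\Bbbk)$, set
$$
c_\sigma=\tfrac12\big(e-\sigma(e)\big)\in\Lambda.
$$
Then $c_{\sigma\tau}=c_\sigma+\sigma(c_\tau)$. Thus, the maps $t_{c_\sigma}\circ\sigma$ form a Galois descent datum on $J_{\kbar}$, which we call the \emph{twisted action}. It is effective because $J$ is projective. So we get a smooth projective surface $Y$ over $\Bbbk$ and a genus-one fibration
$$
\theta\colon Y\longrightarrow\Pp^1
$$
such that $Y_{\kbar}=J_{\kbar}$ and $\theta_{\kbar}=\vartheta_{\kbar}$. Let $U\subset\Pp^1$ be the open subset over which $\theta$ is smooth, and let $Y_U$ and $J_U$ be its preimages.

\begin{lemma}
\label{lemma:conic-bundle}
There is a conic bundle $f\colon Y\to B$ over a smooth conic $B$, defined over $\Bbbk$, whose geometric fibers are bisections of $\theta$. Its singular geometric fibers are the eight curves
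$$
D_i=C_{(e+e_i)/2}+C_{(e-e_i)/2},\qquad 1\le i\le 8.
$$
If the frame is diagonal, then they all lie over $\Bbbk$-points of $B$, and in particular $B\simeq\Pp^1_{\Bbbk}$.
\end{lemma}

\begin{proof}
By \eqref{eq:height}, each $D_i$ consists of two $(-1)$-curves meeting transversally at one point, and the curves $D_1,\ldots,D_8$ are pairwise disjoint. Contracting one component of $D_1$ turns the other into a smooth rational curve of self-intersection $0$. Hence, $|D_1|$ is a base point free pencil of rational curves, and $D_2,\ldots,D_8$ are among its members. We have $F\cdot D_1=2$, and $F$ has positive degree on every irreducible curve other than a fiber of $\theta$. So $-K_Y$ is relatively ample for this pencil, which is therefore a conic bundle. It has $8-K_Y^2=8$ singular fibers.

For $v$ in the frame, the twisted action of $\sigma$ maps $C_{(e+v)/2}$ to $C_{(e+\sigma(v))/2}$. Thus, it permutes the curves $D_i$, so the conic bundle descends to $\Bbbk$. If the frame is diagonal, then every $D_i$ is preserved.
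\end{proof}

Let $z$ be a geometric point of $B$ such that $f^{-1}(z)$ is smooth. Then $\theta\colon f^{-1}(z)\to\Pp^1$ is a double cover branched at two points. We denote this pair of points by $\Delta_z$.

\begin{lemma}
\label{lemma:branch}
For each geometric point $t$ of $\Pp^1$, there are only finitely many $z$ such that $t\in\Delta_z$.
\end{lemma}

\begin{proof}
If $t\in\Delta_z$, then the scheme $f^{-1}(z)\cap\theta^{-1}(t)$ is not reduced. But $\theta^{-1}(t)$ is an integral curve on which $f$ is nonconstant, and we are in characteristic zero. So almost all fibers of $f|_{\theta^{-1}(t)}$ are reduced.
\end{proof}

Let us conclude this section by showing that $Y$ need not have $\Bbbk$-points.

\begin{example}
\label{example:pointless}
Let $B\subset\Pp^2_{\Bbbk}$ be a smooth conic with $B(\Bbbk)=\varnothing$, let $q_0$, $q_1$, $q_2$ be general ternary quadratic forms, and let $Y$ be the double cover of $B\times\Pp^1_{u,v}$ given by
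$$
w^2=q_0u^2+q_1uv+q_2v^2.
$$
The first projection is a conic bundle with eight singular fibers. The second one is an anticanonical genus-one fibration with integral geometric fibers, so its Jacobian is the blow up $J$ of a del Pezzo surface of degree $1$ \cite[Section~2]{CLOP}. Identify $Y_{\kbar}$ with $J_{\kbar}$ so that one singular conic is $C_0+C_e$. Then $e^2=4$ by \eqref{eq:height}. The Galois group acts on $Y_{\kbar}$ by maps of the form $t_{c_\sigma}\circ\sigma$, and it preserves the class of the conics, which gives $\sigma(e)+2c_\sigma=e$. Hence, the frame containing $e$ is invariant, and $Y$ is the surface constructed above.
\end{example}

\section{The construction}
\label{sec:construction}

We keep the notation of Section~\ref{sec:fibrations}, and we continue to assume that $S$ has an invariant frame. Set
$$
W=Y_U\times_U Y_U\qquad\text{and}\qquad T=W/\mathfrak S_2,
$$
where $\mathfrak S_2$ swaps the factors. Then $T$ is a smooth geometrically irreducible threefold that parametrizes effective divisors of degree $2$ on smooth fibers of $\theta$. Over $\kbar$, use the group law on the fibers to define
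$$
s\colon T\longrightarrow J_U,\qquad \{P_1,P_2\}\longmapsto P_1+P_2-e.
$$
We use the same letter for the induced morphism $W\to J_U$.

\begin{lemma}
\label{lemma:sum}
The morphism $s\colon T\to J_U$ is defined over $\Bbbk$, and its fibers are smooth conics. If $Y(\Bbbk)$ is Zariski dense in $Y$, then $T(\Bbbk)$ is Zariski dense in $T$.
\end{lemma}

\begin{proof}
For $\sigma\in\Gal(\kbar/\Bbbk)$, we have
$$
\big(\sigma(P_1)+c_\sigma\big)+\big(\sigma(P_2)+c_\sigma\big)-e=\sigma(P_1+P_2-e),
$$
so $s$ is defined over $\Bbbk$. Its geometric fibers are complete linear systems of degree $2$ on curves of genus $1$.

The restriction of $s$ to the diagonal $Y_U\subset T$ is the dominant map $P\mapsto 2P-e$. So, if $Y(\Bbbk)$ is dense, then $s^{-1}(R)\simeq\Pp^1_{\Bbbk}$ for a dense set of points $R\in J_U(\Bbbk)$, and the last assertion follows.
\end{proof}

Now we describe the second fibration. Let $V\subset B\times B$ be the open subset of pairs $(z_1,z_2)$ such that both fibers $f^{-1}(z_i)$ are smooth and $\Delta_{z_1}\cap\Delta_{z_2}=\varnothing$. It is nonempty by Lemma~\ref{lemma:branch}. Let $W^\circ$ be the preimage of $V$ in $Y\times_{\Pp^1}Y$. The fiber of $W^\circ\to V$ over $(z_1,z_2)$ is
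$$
G_{z_1,z_2}=f^{-1}(z_1)\times_{\Pp^1}f^{-1}(z_2).
$$
This is a smooth connected $(\mathbb Z/2)^2$-cover of $\Pp^1$ branched at the four points of $\Delta_{z_1}\cup\Delta_{z_2}$, so it has genus~$1$. Thus, $W^\circ\to V$ is a smooth proper family of genus-one curves, and $W^\circ\cap W$ is dense in both $W^\circ$ and $W$.

The pullback $H$ of $\cO_{\Pp^1}(1)$ has degree $4$ on $G_{z_1,z_2}$. Hence, for every $x\in G_{z_1,z_2}$, there is a unique point $\psi(x)\in G_{z_1,z_2}$ such that
$$
\psi(x)\sim H-3x.
$$
This defines a finite surjective $\Bbbk$-morphism $\psi\colon W^\circ\to W^\circ$ over $V$. If we choose an origin $o$ on a geometric fiber such that $4o\sim H$, then $\psi$ becomes multiplication by $-3$. Since $\psi$ commutes with $\mathfrak S_2$, it induces a dominant rational map $\psi\colon T\dashrightarrow T$ over $\Bbbk$. Put
$$
s'=s\circ\psi\colon T\dashrightarrow J.
$$

\begin{lemma}
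\label{lemma:nonconstant}
The map $s'$ is nonconstant on a general fiber of $s$.
\end{lemma}

\begin{proof}
We may work over an uncountable algebraically closed field. Suppose that the assertion fails. Then $s\circ\psi=\phi\circ s$ for a rational map $\phi\colon J\dashrightarrow J$. Call a point $x\in W^\circ$ \emph{good} if
\begin{itemize}
\item the points $\psi^n(x)$, $n\ge 0$, are pairwise distinct and lie in $W$,
\item the map $\phi$ is defined at all points $s(\psi^n(x))$,
\item the point $s(x)$ does not lie on a section of $\vartheta$.
\end{itemize}
Since $\Lambda$ is countable, all points outside a countable union of proper closed subsets are good.

Let $R$ be the image under $s$ of a good point, and let $E\subset W$ be the fiber of $s$ over $R$. It consists of the pairs $(P,R+e-P)$, where $P$ runs through a smooth fiber of $\theta$. So $E$ is an irreducible curve, all but countably many of its points are good, and both $z_1=f(P)$ and $z_2=f(R+e-P)$ are nonconstant on $E$.

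Let $Z\subset J$ be the Zariski closure of the set $\{\phi^n(R)\}_{n\ge 0}$. Take any good point $x\in E$, and let $G_{z_1,z_2}$ be the curve through it. The points $\psi^n(x)$ are dense in $G_{z_1,z_2}$, and $s(\psi^n(x))=\phi^n(R)$. Hence, $Z$ is the closure of $s(G_{z_1,z_2}\cap W)$. As $s$ commutes with the projections to $\Pp^1$, we see that $Z$ is an irreducible curve, and the cover $G_{z_1,z_2}\to\Pp^1$ factors through its normalization $\widetilde Z$. Therefore, all branch points of $\widetilde Z\to\Pp^1$ lie in $\Delta_{z_1}\cup\Delta_{z_2}$.

The curve $Z$ does not depend on $x$. By Lemma~\ref{lemma:branch}, we can choose a good point $x\in E$ such that $\Delta_{z_1}\cup\Delta_{z_2}$ misses any given point of $\Pp^1$. So $\widetilde Z\to\Pp^1$ is \'etale, which means that $Z$ is a section of $\vartheta$. This is impossible, because $R\in Z$.
\end{proof}

Let $\mathcal Z\subset J\times J$ be the closure of the image of $(s,s')$. By Lemma~\ref{lemma:nonconstant}, it is a threefold. Choose a dense open subset $J^\circ\subset J_U$ over which the first projection $\mathcal Z\to J$ is flat, and such that its fiber over every geometric point $R$ of $J^\circ$ is the integral rational curve
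$$
\Gamma_R=\overline{s'\big(s^{-1}(R)\big)}.
$$
Then $R\mapsto\Gamma_R$ is a $\Bbbk$-morphism $\chi\colon J^\circ\to\Hilb(J)$. Since $s'$ is dominant, the curves $\Gamma_R$ sweep out $J$. In particular, $\chi$ is nonconstant.

\begin{lemma}
\label{lemma:two-parameters}
Suppose that $\rho(S)=1$. Then $\chi\circ s'$ is nonconstant on a general fiber of $s$.
\end{lemma}

\begin{proof}
Otherwise, $\chi$ contracts $\Gamma_R$ for general $R$. Then the image of $\chi$ is a curve, and the Stein factorization of $\chi$ gives a $\Gal(\kbar/\Bbbk)$-invariant pencil on $S_{\kbar}$ whose general member is an irreducible rational curve. Since $\rho(S)=1$, this pencil is contained in $|-nK_{S_{\kbar}}|$ for some $n\ge 1$. Let $m_1,\ldots,m_r$ be its multiplicities at the base points, including the infinitely near ones. After we resolve them, a general member has self-intersection $0$ and anticanonical degree $2$. Thus,
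$$
\sum_{i=1}^r m_i^2=n^2\qquad\text{and}\qquad\sum_{i=1}^r m_i=n-2.
$$
This gives $n\ge 2$ and $n^2\le(n-2)^2$, which is absurd.
\end{proof}

\begin{theorem}
\label{thm:criterion}
Let $S$ be a del Pezzo surface of degree $1$ over a field $\Bbbk$ of characteristic zero. Suppose that $S$ has an invariant frame for which $T(\Bbbk)$ is Zariski dense in $T$. Then $S$ is unirational over $\Bbbk$.
\end{theorem}

\begin{proof}
By \cite[Corollary~8]{KollarMella}, we may assume that $\rho(S)=1$. Let $\ell$ be the fiber of $s$ through a point of $T(\Bbbk)$. Then $\ell\simeq\Pp^1_{\Bbbk}$. Since $T(\Bbbk)$ is dense, Lemma~\ref{lemma:two-parameters} allows us to choose this point so that, on a dense open subset $\ell^\circ\subset\ell$, the map $\psi$ is defined, $s'$ takes values in $J^\circ$, and $\chi\circ s'$ is nonconstant. Set
$$
\Sigma=\big\{(x,y)\in\ell^\circ\times T\ \big|\ s'(x)=s(y)\big\}.
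$$
By Lemma~\ref{lemma:sum}, the projection $\Sigma\to\ell^\circ$ is a smooth conic bundle. It has the section $x\mapsto(x,\psi(x))$, so the surface $\Sigma$ is rational over $\Bbbk$.

Consider the rational map $\Sigma\dashrightarrow J$ given by $(x,y)\mapsto s'(y)$. The closure of its image contains the curve $\Gamma_{s'(x)}$ for every geometric point $x$ of $\ell^\circ$. Infinitely many of these curves are distinct, because $\chi\circ s'$ is nonconstant on $\ell^\circ$. So the map is dominant, and $S$ is unirational.
\end{proof}

\section{The number field case}
\label{sec:global}

Let $\Bbbk$ be a number field with ring of integers $\cO_{\Bbbk}$. In this section, we prove the following result and deduce Theorem~\ref{thm:global} and Corollary~\ref{cor:twists} from it.

\begin{theorem}
\label{thm:diagonal}
Every del Pezzo surface of degree $1$ over $\Bbbk$ that has a diagonal frame is unirational over~$\Bbbk$.
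\end{theorem}

Our arithmetic input is the theorem on linear patterns of primes. It is due to Green, Tao and Ziegler for $\Bbbk=\Q$ \cite{GreenTao,GTZ}, and to Kai in general. We use \cite[Theorem~1.1]{Kai} with prescribed signs at the real places, as described after that statement, and we need only the following consequence of the asymptotic formula.

\begin{theorem}
\label{thm:primes}
Let $p_0,\ldots,p_n\in\cO_{\Bbbk}[x,y]$ be polynomials of degree $1$ such that
\begin{itemize}
\item their linear parts are pairwise linearly independent over $\Bbbk$,
\item their linear parts are all totally positive at some point of $\Bbbk^2$,
\item no nonzero prime ideal of $\cO_{\Bbbk}$ contains all values of $p_0\cdots p_n$ on $\cO_{\Bbbk}^2$.
\end{itemize}
Then the points of $\cO_{\Bbbk}^2$ at which all $p_i$ are totally positive prime elements are Zariski dense in $\mathbb A^2_{\Bbbk}$.
\end{theorem}

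The next lemma is a special case of results in \cite{BMS,HSW,Kai}. We include a short proof that follows \cite{HSW}.

\begin{lemma}
\label{lemma:density}
Let $Y$ be a smooth projective surface over $\Bbbk$ with a conic bundle $f\colon Y\to\Pp^1_{\Bbbk}$. Suppose that $f$ has singular fibers, and that they all lie over $\Bbbk$-points. Then $Y(\Bbbk)$ is Zariski dense in $Y$.
\end{lemma}

\begin{proof}
Choose a coordinate $z$ such that the singular fibers lie over $\infty$ and $r_1,\ldots,r_n\in\Bbbk$. Let $\alpha\in\Br(\Bbbk(z))$ be the class of the generic fiber, and let $d_i\in\cO_{\Bbbk}\setminus\{0\}$ represent its residue at $r_i$. Since $\Br(\mathbb A^1_{\Bbbk})=\Br(\Bbbk)$, we have
$$
\alpha=\alpha_0+\sum_{i=1}^n(d_i,z-r_i)
$$
for some $\alpha_0\in\Br(\Bbbk)$, where the brackets denote quaternion algebras.

Over the field $\Bbbk((z^{-1}))$, this becomes $\alpha=\alpha_0+(d_1\cdots d_n,z)$. On the other hand, the fiber over $\infty$ is a conic of rank $2$ and $Y$ is smooth. Diagonalizing its equation over $\Bbbk[[z^{-1}]]$, we can therefore write the conic bundle as $x_0^2-\delta x_1^2=cz^{-1}x_2^2$ with $c,\delta\in\Bbbk^*$. Thus, $\alpha=(\delta,cz)$ over $\Bbbk((z^{-1}))$. Comparing residues, we see that $\delta=d_1\cdots d_n$ modulo squares, and then $\alpha_0=(\delta,c)$. Hence, $\alpha=\sum(d_i,c(z-r_i))$. Multiplying $z$ and all $r_i$ by $cN^2$ for a suitable positive integer $N$, we may assume that
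$$
\alpha=\sum_{i=1}^n(d_i,z-r_i)\qquad\text{with}\qquad r_1,\ldots,r_n\in\cO_{\Bbbk}.
$$

Let $M$ be a positive integer that is divisible by $n!$ and by $8d_1\cdots d_n$ in $\cO_{\Bbbk}$. Set
$$
p_0=1+My\qquad\text{and}\qquad p_i=1+Mx-M^2r_i(1+My)\quad\text{for }1\le i\le n.
$$
The linear parts are pairwise independent, and they are totally positive at $(m,1)$ for a large integer $m$. Modulo a prime ideal that divides $M$, every $p_i$ equals $1$. Modulo any other prime ideal, the residue field has more than $n$ elements, so we can make all $p_i$ nonzero by taking $y=0$ and a suitable $x$. Thus, Theorem~\ref{thm:primes} applies.

Let $p$ be a totally positive prime element with $p\equiv 1\pmod M$. Then $p$ is a square at all infinite places and at all places dividing $2d_i$. At every other place except $(p)$, both $p$ and $d_i$ are units. So $(d_i,p)$ is locally trivial away from one place, and the reciprocity law gives $(d_i,p)=0$ in $\Br(\Bbbk)$.

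Now, take $(x,y)\in\cO_{\Bbbk}^2$ at which $p_0,\ldots,p_n$ are totally positive prime elements, and put
$$
z_0=\frac{1+Mx}{M^2(1+My)}.
$$
Then $z_0-r_i=p_i/(M^2p_0)$, so $\alpha(z_0)=\sum(d_i,p_ip_0)=0$. This means that $f^{-1}(z_0)\simeq\Pp^1_{\Bbbk}$. By Theorem~\ref{thm:primes}, we get infinitely many values $z_0$ in this way, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagonal}]
Let $Y$ and $T$ be constructed from a diagonal frame. By Lemmas~\ref{lemma:conic-bundle} and~\ref{lemma:density}, the set $Y(\Bbbk)$ is Zariski dense. So $T(\Bbbk)$ is Zariski dense by Lemma~\ref{lemma:sum}, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
If $\rho(S)\ge 2$, use \cite[Corollary~8]{KollarMella}. If $\rho(S)=1$, use Lemma~\ref{lemma:existence}(iii) and Theorem~\ref{thm:diagonal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twists}]
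The twisted surface is split by $\Bbbk(\sqrt c)$. So it is unirational by Theorem~\ref{thm:global}, and its $\Bbbk$-points are Zariski dense. By Merel's theorem \cite{Merel}, the $\Bbbk$-rational torsion points of elliptic curves over $\Bbbk$ have bounded order. Hence, the $\Bbbk$-points that are torsion on their anticanonical curves lie on a fixed curve, and the remaining $\Bbbk$-points lie on infinitely many smooth anticanonical curves.
\end{proof}

\section{The local case}
\label{sec:local}

Let $\Bbbk$ be a local field. By Example~\ref{example:pointless}, we cannot expect to find points on $Y$. However, the threefold $T$ always has them.

\begin{theorem}
\label{thm:invariant}
Every del Pezzo surface of degree $1$ over $\Bbbk$ that has an invariant frame is unirational over $\Bbbk$.
\end{theorem}

\begin{proof}
Choose any $t\in U(\Bbbk)$, and let $Y_t$ and $J_t$ be the fibers of $\theta$ and $\vartheta$ over $t$. Then $Y_t$ is the torsor under the elliptic curve $J_t$ given by the value of the cocycle $c_\sigma$ at $t$. Since $2c_\sigma=e-\sigma(e)$ is a coboundary, the period of $Y_t$ divides $2$.

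Over a finite extension of $\Q_p$, the index of a curve of genus $1$ equals its period \cite{Lichtenbaum}. Over $\R$ and $\mathbb C$, the index of every curve divides $2$. Thus, in all cases, $Y_t$ has a divisor of degree $2$ defined over $\Bbbk$, which can be chosen effective by the Riemann--Roch theorem. So $T(\Bbbk)\ne\varnothing$.

The threefold $T$ is smooth and geometrically irreducible. Hence, $T(\Bbbk)$ is Zariski dense by the implicit function theorem, and we conclude by Theorem~\ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Combine Theorem~\ref{thm:invariant} with assertions (ii) and (i) of Lemma~\ref{lemma:existence}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all-surfaces}]
The second assertion follows from the first one, applied over the fixed field of a Sylow $2$-subgroup of the image of $\Gal(\kbar/\Bbbk)$ in the automorphism group of $\Pic(X_{\kbar})$. So we suppose that this image is a $2$-group. Our assumptions survive birational contractions. Hence, by \cite{Iskovskikh}, we may assume that $X$ is a del Pezzo surface or a conic bundle.

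If $X$ is a del Pezzo surface of degree $1$, we apply Theorem~\ref{thm:local}(i). If its degree is at least $2$, then it is unirational by \cite[Theorem~A.1]{CLOP}, because $X(\Bbbk)$ is Zariski dense.

Finally, let $X$ be a conic bundle. Since $X(\Bbbk)\ne\varnothing$, there is a $\Bbbk$-morphism $h\colon\Pp^1_{\Bbbk}\to X$ such that the pullback of the tangent bundle of $X$ is ample \cite[Theorem~1.4]{KollarLocal}. The image of $h$ is not contained in a fiber, since otherwise this pullback would have a nonzero map to the trivial line bundle. After base change along the induced map from $\Pp^1_{\Bbbk}$ to the base, the conic bundle acquires a section. This gives a $\Bbbk$-rational surface that dominates $X$.
\end{proof}

\end{document}
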